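# Sparse Spanning Subgraphs in $\tilde\Theta(\sqrt m)$ Probes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A local computation algorithm for sparse spanning subgraphs decides, for any queried edge, whether it belongs to one fixed connected spanning subgraph with at most $(1+\varepsilon)n$ edges. On bounded-degree graphs the probe complexity of this problem was known to lie between $\Omega(\sqrt n)$ and $\tilde O(n^{2/3})$. On general graphs the best upper bound was $\tilde O(n)$. We show that for fixed $\varepsilon$ it is $\tilde\Theta(\sqrt m)$ on graphs with $m$ edges, and in particular $\tilde\Theta(\sqrt n)$ at bounded degree. The method also gives spectral sparsifiers with $\tilde O(\sqrt m)$ probes and, at bounded degree, spanners of stretch $O(\log n)$ with $O(\sqrt n\log n)$ probes. The main tool is an edge-by-edge overlap bound for randomly stopped walks, a kind of walk that Yoshida used for tolerant testing of Unique Games.

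## 1. Introduction

Let $G=(V,E)$ be a connected simple graph on $V=[n]$, with degrees $d_x$. We use the standard probes for local spanner algorithms [PRVY19, ACLP23]:

- A *degree probe* returns $d_x$.
- A *neighbor probe* returns the $i$th neighbor of $x$.
- An *adjacency probe* returns the position of $y$ in the list of $x$, or reports that $xy\notin E$.

A *local computation algorithm* (LCA) receives an edge and answers "keep" or "drop". Queries share a read-only random tape and nothing else. The *output* is the set of edges that would be kept. We measure the worst-case number of probes per query.

The algorithm knows $n$ and a bound $m$ with $\max(n,|E|)\le m\le n^2$. We assume that $n$ exceeds a large constant. "With high probability" (w.h.p.) means with probability $1-O(n^{-2})$.

### Previous results

Levi, Ron and Rubinfeld [LRR14] introduced the problem of locally computing a connected spanning subgraph with $(1+\varepsilon)n$ edges. They proved that $\Omega(\sqrt n)$ probes are necessary at bounded degree, and left the complexity on general bounded-degree graphs open.

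For maximum degree $\Delta$, the best upper bound is $\tilde O(n^{2/3})\operatorname{poly}(\Delta/\varepsilon)$, due to Lenzen and Levi [LL18]. Their subgraph has stretch $O(\log n\,(\Delta+\log n)/\varepsilon)$. The bound $\tilde O(\sqrt n)$ was known for special classes, such as expanders and clusterable graphs [LMT24, PW26].

Without a degree bound, the best result is $\tilde O(n/\varepsilon)$, due to Bodwin and Fleischmann [BF24]. They record as open Rubinfeld's question [Rub17, Problem 1] of whether $o(n)$ is achievable on all graphs with $O(n)$ edges. Parter, Rubinfeld, Vakilian and Yodpinyanee [PRVY19] proved a lower bound of $\Omega(\min\{\sqrt n,n^2/m\})$ for outputs with $o(m)$ edges.

### New results

Throughout, $0<\varepsilon\le1$.

**Theorem 1.** There is an LCA making $O(\varepsilon^{-3}\sqrt m\log^7 n)$ probes whose output is always a connected spanning subgraph, and w.h.p. has at most $(1+\varepsilon)n$ edges. Without adjacency probes, $O(\varepsilon^{-3}(m/\sqrt n)\log^5n)$ probes suffice.

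**Theorem 2.** There is a constant $c>0$ such that the following holds whenever $n\le k\le cm$ and $m\le cn^2$. Suppose that on every connected graph with $n$ vertices and at most $m$ edges, an LCA outputs a connected spanning subgraph with at most $k$ edges with probability at least $2/3$. Then it makes $\Omega(n\sqrt m/k)$ probes.

Either bound in Theorem 1 closes the gap between $\sqrt n$ and $n^{2/3}$, up to logarithmic factors, and answers Rubinfeld's question. With Theorem 2, the complexity for fixed $\varepsilon$ is $\tilde\Theta(\sqrt m)$ throughout $Cn\le m\le n^2$, for a constant $C$. Theorem 2 also shows that the $\tilde O(n^{2/3})$ probes used in [ACLP23] for 5-spanners with $\tilde O(n^{4/3})$ edges are optimal up to logarithmic factors.

**Theorem 3.** For graphs of maximum degree $\Delta$, there is an LCA making $\sqrt n\log n\cdot\operatorname{poly}(\Delta/\varepsilon)$ degree and neighbor probes. Its output is always a spanner of stretch $\log n\cdot\operatorname{poly}(\Delta/\varepsilon)$, and has at most $(1+\varepsilon)n$ edges in expectation.

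For fixed $\Delta$ and $\varepsilon$, this improves both the probe complexity and the stretch of [LL18]. Cubic graphs of logarithmic girth show that stretch $\Omega(\log n)$ is necessary when $\varepsilon<1/2$.

**Theorem 4.** There is an LCA making $O(\sqrt m\log^6n)$ probes that also assigns a weight to each kept edge. W.h.p. its output $\tilde G$ has $O(\varepsilon^{-2}n\log^4n)$ edges, and the Laplacians satisfy $(1-\varepsilon)L_G\preceq L_{\tilde G}\preceq(1+\varepsilon)L_G$.

For fixed $\varepsilon<1$ and $m\ge C_\varepsilon n\log^4 n$, Theorem 2 shows that this probe bound is also optimal up to logarithmic factors.

### The idea and its sources

Order the edges randomly. Drop an edge $uv$ if random walks from $u$ and from $v$, using only earlier edges, are seen to meet. This never disconnects the graph. The difficulty is to prove that the walks meet for almost all redundant edges, although they need not mix.

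Yoshida [Yos26], building on the collision tester of Goldreich and Ron [GR99], uses *ambiguity* in place of mixing. A geometrically stopped walk carries a label. Its ambiguity is the probability mass that must be discarded so that the endpoint determines the label. He shows that on any graph, a Unique Games instance that is far from satisfiable produces constant ambiguity from many starting points, and that this can be detected at square-root cost.

Following Yoshida, we use stopped walks. Their overlap witnesses a cycle through $uv$, and coincides with ambiguity if we label a walk by the end of $uv$ at which it started. We need it separately for each edge, with only $\varepsilon n$ exceptions. We obtain it by a gradient estimate and a rank-one update, whereas Yoshida uses a peeling argument.

The gradient estimate is related to the entropy method for random walks [BDKY15]. Fei and Rubinfeld [FR26] also avoid peeling, in their analysis of bipartiteness testing. Our estimate holds for *every weighting of the endpoints*. Weighting endpoints by their probe cost gives the bound $\sqrt m$.

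## 2. Ambiguity at almost every edge

Write $R_H(u,v)$ for effective resistance in $H$, which is infinite between different components. We use the following standard facts [LP16]. Resistance is a metric, is at most the graph distance, and does not increase when edges are added. It is the least energy of a unit flow from $u$ to $v$, and
$$R_H(u,v)=\sup_f\big(2(f_u-f_v)-f^\top L_Hf\big),\qquad \frac1{R_H(u,v)}=\min_{f_u-f_v=1}f^\top L_Hf .$$
By Foster's theorem, the resistances of the edges of a multigraph sum to less than its number of vertices. With the parallel law, this gives:

**(F)** In a multigraph $H$ on $n$ vertices, at most $2n$ edges $e=uv$ have $R_{H-e}(u,v)>1$.

Fix *stopping rates* $\lambda_x>0$ for $x\in V$, and put $\Lambda=\sum_x\lambda_x$. At a vertex $x$, the *stopped walk* on a graph $H$ stops with probability $\lambda_x/(\lambda_x+\deg_Hx)$. Otherwise it moves to a uniform neighbor. Let $p^H_u(x)$ be the probability that the walk from $u$ stops at $x$. Then
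$$(\deg_Hu+\lambda_u)\,p^H_u(x)=\lambda_u\mathbf 1[u=x]+\sum_{v\sim u}p^H_v(x).\tag{1}$$
Put $A_H=L_H+\operatorname{diag}(\lambda_x)$ and $\Gamma_H=A_H^{-1}$. The unique solution of (1) is $p_u^H(x)=\lambda_x\Gamma_H(u,x)$. A walk must reach $x$ before it can stop there, so $0\le\Gamma_H(u,x)\le\Gamma_H(x,x)$.

For a weight $w:V\to(0,\infty)$, put $\|f\|_w=\sum_xw_x|f(x)|$.

**Definition.** The pair $u,v$ is *$w$-ambiguous in $H$* if
$$\sum_xw_x\min\{p^H_u(x),p^H_v(x)\}\ \ge\ \tfrac14\big(\|p^H_u\|_w+\|p^H_v\|_w\big).\tag{2}$$

For $w=\mathbf 1$, the left side is Yoshida's ambiguity of the two-label measure $(p_u^H,p_v^H)$. Note that (2) is linear in $w$.

**Lemma 5 (gradient estimate).** For every graph $H$ on $V$ and every weight $w$, writing $p=p^H$,
$$\sum_{uv\in E(H)}\left(\frac{\|p_u-p_v\|_w}{\|p_u\|_w+\|p_v\|_w}\right)^2\le18\Lambda\ln n .$$

*Proof.* We may treat each component separately, so all the numbers $a_u(x)=w_xp_u(x)$ are positive. Let $\alpha=1+1/\ln n\le2$. Write
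$$a_u(x)=N_u\,\pi_u(x)^\alpha,$$
where $N_u>0$ and $\pi_u$ is a probability vector. Put $\delta_{uv}=\|\pi_u-\pi_v\|_1$.

By (1), for all $u$ and $x$,
$$\sum_{v\sim u}\frac{a_v(x)}{a_u(x)}\le\deg_Hu+\lambda_u.\tag{3}$$
The inequality $z^{\alpha-1}\ge1+(\alpha-1)\ln z$ and Pinsker's inequality give
$$\sum_x\pi_u(x)\frac{a_v(x)}{a_u(x)}=\frac{N_v}{N_u}\sum_x\pi_v(x)\left(\frac{\pi_v(x)}{\pi_u(x)}\right)^{\alpha-1}\ge\frac{N_v}{N_u}\left(1+\frac{\delta_{uv}^2}{2\ln n}\right).$$
Average (3) over $x\sim\pi_u$, sum over $u$, and subtract $2|E(H)|$. Since $N_u/N_v+N_v/N_u\ge2$, we obtain
$$\sum_{uv\in E(H)}\left(\frac{(N_u-N_v)^2}{N_uN_v}+\frac{\delta_{uv}^2}{\ln n}\right)\le\Lambda.\tag{4}$$

Next, $1/3\le n^{1-\alpha}\le\sum_x\pi_u(x)^\alpha\le1$, and $z\mapsto z^\alpha$ is 2-Lipschitz on $[0,1]$. Hence
$$\|a_u\|_1+\|a_v\|_1\ge\frac{N_u+N_v}3,\qquad \|a_u-a_v\|_1\le|N_u-N_v|+2\min(N_u,N_v)\,\delta_{uv}.$$
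The ratio in the lemma is therefore at most $3\big(|N_u-N_v|/(N_u+N_v)+\delta_{uv}\big)$. Its square is at most $18\ln n$ times the corresponding term of (4). ∎

In Lemma 5 the two walks might overlap only because they cross $uv$ itself. The next proposition removes that edge.

**Proposition 6.** For every graph $H$ on $V$, weight $w$ and $\ell\ge0$, at most
$$300(1+\ell)^2\Lambda\ln n$$
edges $e=uv$ of $H$ satisfy $R_{H-e}(u,v)\le\ell$ while $u,v$ is not $w$-ambiguous in $H-e$.

*Proof.* Consider such an edge. Write $p=p^H$, $q=p^{H-e}$, $\Gamma=\Gamma_{H-e}$ and $b=\mathbf 1_u-\mathbf 1_v$. Put
$$r=b^\top\Gamma b=\sup_f\big(2b^\top f-f^\top A_{H-e}f\big)\le R_{H-e}(u,v)\le\ell .$$
Since $A_H=A_{H-e}+bb^\top$, the Sherman–Morrison formula gives $\Gamma_H=\Gamma-\Gamma bb^\top\Gamma/(1+r)$. Therefore
$$p_u=q_u-\theta_u(q_u-q_v),\qquad p_v=q_v+\theta_v(q_u-q_v),$$
where
$$\theta_u=\frac{\Gamma(u,u)-\Gamma(u,v)}{1+r},\qquad\theta_v=\frac{\Gamma(v,v)-\Gamma(u,v)}{1+r}.$$
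These coefficients are nonnegative and sum to $r/(1+r)$. So $p_u$ and $p_v$ are convex combinations of $q_u$ and $q_v$, and
$$p_u-p_v=\frac{q_u-q_v}{1+r}.$$

Let $W=\|q_u\|_w+\|q_v\|_w$. The failure of (2) means that $\|q_u-q_v\|_w>W/2$. Convexity gives $\|p_u\|_w+\|p_v\|_w\le2W$. Thus $e$ contributes more than $1/(16(1+\ell)^2)$ to the sum in Lemma 5. Finally, $16\cdot18\le300$. ∎

## 3. Finding a cycle through a given edge

**Lemma 7 (birthday bound).** Suppose two distributions on a finite set both dominate a nonzero vector $\nu\ge0$. Take $\lceil20/\|\nu\|_2\rceil$ independent samples from each. With probability at least $1/5$, some value occurs in both samples.

*Proof.* First let the two sample sizes be independent Poisson variables of mean $\kappa=1/\|\nu\|_2$. Since $\kappa\nu_y\le1$, a value $y$ occurs in both samples with probability at least
$$(1-\exp(-\kappa\nu_y))^2\ge0.39\,\kappa^2\nu_y^2 .$$
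These events are independent, so one of them occurs with probability at least $1-\exp(-0.39)>0.3$. Each sample size exceeds $20\kappa$ with probability at most $1/20$. ∎

### Stopping rates

For a parameter $\lambda\in(0,1]$, set
$$\bar d=\lceil m/n\rceil,\qquad D_x=\min(d_x,\bar d),\qquad\lambda_x=\lambda d_x/D_x .$$
Then $\lambda_x\ge\lambda$ and $\Lambda\le\lambda\sum_x(1+d_x/\bar d)\le3\lambda n$. We use these same rates on every subgraph of $G$.

Call a pair *good in $H$* if it is both $\mathbf 1$-ambiguous and $D$-ambiguous in $H$. By Proposition 6, every spanning subgraph $H$ of $G$ satisfies
$$\#\{e=uv\in E(H):R_{H-e}(u,v)\le\ell,\ \ u,v\text{ not good in }H-e\}\le1800(1+\ell)^2\lambda n\ln n.\tag{5}$$

### Ranks

A *port* is a position in an adjacency list, so each edge has two ports. The tape gives each port an independent uniform value in $[0,1]$. The *rank* of an edge is the larger of its two port values. (A similar two-ended sampling appears in [ACLP23].)

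Let $G_s$ consist of the edges of rank less than $s$. It contains each edge independently with probability $s^2$. Given $s$, call a port *active* if its value is less than $s$. Once $d_x$ is known, the active ports of $x$ can be read from the tape without probes. Finding the rank of the edge at a given port takes one neighbor probe and one adjacency probe.

Call the port values *regular* if the following hold for all $x$ and all $s\in(0,1]$, where $C$ is a large constant:

1. The number $c_x$ of active ports of $x$ is at most $C(sd_x+\ln n)$.
2. At most $C(sD_x+\ln n)$ of the first $D_x$ ports of $x$ are active.
3. At least $s^2D_x/C-C\ln n$ of the first $D_x$ edges at $x$ lie in $G_s$.

The values are regular w.h.p. To see this, apply Chernoff bounds at the powers of two $s\in[1/(2n),1]$, take a union bound, and use monotonicity in $s$.

### The procedure $\mathrm{Meet}(e,s)$

Let $e=uv$ and $H=G_s-e$. A *trial* from a given starting vertex has two phases.

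- **Walk.** At $x$, stop with probability $\lambda_x/(\lambda_x+c_x)$. Otherwise examine a uniform active port of $x$. Cross its edge if that edge lies in $H$, and stay at $x$ if not. Repeat until the walk stops.
- **Scan.** At the final vertex $x$, examine all active ports among the first $D_x$. Mark the set $S_x$ consisting of $x$ and the $H$-neighbors found by this scan.

The *cost* of a trial is one plus the number of port examinations.

In one *round*, run independent trials from $u$ until their total cost reaches
$$T=\lceil C_1\lambda^{-1}\sqrt m\ln^2n\rceil,$$
where $C_1$ is a large constant. Abandon any unfinished trial. Do the same from $v$. The round succeeds if some vertex is marked from both sides.

$\mathrm{Meet}$ runs $\lceil100\ln n\rceil$ independent rounds and succeeds if any round does.

**Proposition 8.** $\mathrm{Meet}(e,s)$ makes $O(\lambda^{-1}\sqrt m\log^3n)$ probes. It succeeds only if $u$ and $v$ are connected in $H=G_s-e$. For any fixed regular port values such that $u,v$ is good in $H$, it succeeds with probability at least $1-n^{-10}$.

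*Proof.* The first two claims are immediate. For the third, it suffices to show that a round succeeds with probability at least $1/10$.

The endpoint distribution of a trial satisfies (1), because the terms for staying in place cancel. It therefore equals $q=p^H$. Put
$$w_x=1+sD_x,\qquad W=\|q_u\|_w+\|q_v\|_w,\qquad\mu=\min(q_u,q_v).$$
Since the pair is good and (2) is linear in the weight, $\sum_x\mu(x)w_x\ge W/4$.

*Cost of a trial.* At $x$, the odds of examining a port rather than stopping are $c_x:\lambda_x$. So in the walk from $u$, the expected number of examinations at $x$ is
$$q_u(x)\,c_x/\lambda_x\le q_u(x)\,C(sD_x+\ln n)/\lambda .$$
A scan at $x$ costs $O(w_x\log n)$. Hence one trial from each side has total expected cost $O(\lambda^{-1}W\log n)$.

*Number of trials.* Regularity gives $|S_x|\ge\max\{1,\ s^2D_x/C-C\ln n\}$. Consequently
$$w_x^2\le2\bar d\,(1+s^2D_x)=O(\bar d\,|S_x|\log n).$$
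For the analysis only, order $V$ uniformly at random, and let $j(x)$ be the first position occupied by an element of $S_x$. Then
$$\mathbb E\,j(x)=\frac{n+1}{|S_x|+1}\le\frac n{|S_x|}.$$
By Jensen's inequality and $n\bar d\le2m$,
$$\mathbb E\,j(x)^{-1/2}\ge\sqrt{|S_x|/n}=\Omega\big(w_x/\sqrt{m\log n}\big).$$
We can therefore fix an order for which $\sum_x\mu(x)j(x)^{-1/2}=\Omega(W/\sqrt{m\log n})$.

Define $\nu_i=\sum_{x:j(x)=i}\mu(x)$. Cauchy–Schwarz gives $\sum_i\nu_i/\sqrt i\le\|\nu\|_2\sqrt{1+\ln n}$, so
$$1\ge\|\nu\|_2=\Omega\big(W/(\sqrt m\log n)\big).$$
On each side, the distribution of $j(\text{endpoint})$ dominates $\nu$. Two trials with the same value of $j$ mark a common vertex.

Imagine that the trials continue without a budget. By Lemma 7, the first $O(\sqrt m\log n/W)$ trials from each side mark a common vertex with probability at least $1/5$. Their total expected cost is $O(\lambda^{-1}\sqrt m\log^2n)$, since $W$ cancels. For large $C_1$, Markov's inequality shows that they exceed the budget with probability at most $1/10$. ∎

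## 4. Proof of Theorem 1

If $\varepsilon<n^{-1/3}$, both probe bounds allow reading the whole graph and returning a canonical spanning tree. So assume $\varepsilon\ge n^{-1/3}$. Set
$$g=\left\lceil\frac{2\ln n}\varepsilon\right\rceil,\qquad\ell=2g,\qquad\lambda=\frac{\varepsilon}{21600(1+\ell)^2\ln^2n}=\Theta\!\left(\frac{\varepsilon^3}{\log^4n}\right).$$

> **Algorithm.** On query $e$, compute its rank $s$. Drop $e$ if and only if $\mathrm{Meet}(e,s)$ succeeds.

All queries use the same port values. The walks for each edge use their own part of the tape. The probe bound follows from Proposition 8.

Let $e_1,e_2,\dots$ be the edges in increasing order of rank. This is a uniformly random order. Let $H_i$ be the graph formed by the first $i$ edges. The call for $e_i$ runs in $H_{i-1}$.

**Connectivity.** If $e_i$ is dropped, its ends are connected in $H_{i-1}$. So the output contains the minimum spanning tree for the ranks.

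**Size.** Call $e_i=uv$ *long* if $R_{H_{i-1}}(u,v)>\ell$. Call it *bad* if it is not long and $u,v$ is not good in $H_{i-1}$. By Proposition 8, w.h.p. every kept edge is long or bad.

The last edge of a cycle of length at most $\ell+1$ is not long. Thus the long edges form a graph of girth greater than $2g+1$. The Moore bound of Alon, Hoory and Linial [AHL02] implies that an $n$-vertex graph with average degree $d\ge2$ and girth at least $2g+1$ has $n\ge(d-1)^g$. The long edges therefore have average degree at most
$$1+n^{1/g}\le1+\exp(\varepsilon/2)\le2+\varepsilon .$$
So there are at most $(1+\varepsilon/2)n$ of them.

To count the bad edges, reveal the order backwards, as in [Cha98]. Given $e_{i+1},e_{i+2},\dots$, the graph $H_i$ is fixed and $e_i$ is uniform among its edges. Let $b$ be the right side of (5). Then $e_i$ is bad with conditional probability at most $b/i$, and
$$\sum_{i\le|E|}b/i\le3b\ln n=\varepsilon n/4 .$$
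Successive conditioning shows that the number $X$ of bad edges satisfies $\mathbb E\,2^X\le\prod_i(1+b/i)\le\exp(\varepsilon n/4)$. Hence
$$\Pr[X\ge\varepsilon n/2]\le\exp(-\varepsilon n/11).$$
So w.h.p. at most $(1+\varepsilon)n$ edges are kept.

**Without adjacency probes.** Read the rank of $xy$ from a tape cell indexed by $\{x,y\}$. Treat every port as active, and let a trial mark only its endpoint.

A trial from $u$ then has expected cost at most $1+\sum_xq_u(x)d_x/\lambda_x\le1+\bar d/\lambda$. For a good pair, $\mu=\min(q_u,q_v)$ has mass at least $1/2$, so $\|\mu\|_2\ge1/(2\sqrt n)$. By Lemma 7 and Markov's inequality, a round with budget $O(\sqrt n\,\bar d/\lambda)$ succeeds with probability at least $1/10$. The rest of the proof is unchanged. ∎

## 5. Proof of Theorem 3

To control the stretch, we run the walks in a subgraph that is kept in its entirety. Put
$$t=\frac\varepsilon{2\Delta},\qquad K=\left\lceil\frac{32}{\varepsilon t}\right\rceil,\qquad\ell=9\Delta^3K^2,\qquad\lambda=\frac{\varepsilon t}{2400(1+\ell)^2\ln n}.$$
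In this section all stopping rates equal $\lambda$. If $n<K$, read the graph and output a canonical spanning tree. So assume $n\ge K$.

**A local forest.** Order the edges lexicographically. Put $uv$ in $F$ if, in the graph of earlier edges, $u$ and $v$ lie in different components and at least one of these has fewer than $K$ vertices. Two truncated searches decide this with $O(\Delta K)$ probes.

The forest $F$ is Kruskal's spanning tree without the edges that merge two components of size at least $K$. At most $n/K$ merges create such a component from two smaller ones, since these merges involve disjoint vertex sets. It follows that $F$ has at most $n/K$ components.

Root each component, and repeatedly detach a lowest subtree with at least $K$ vertices. This partitions $V$ into at most $2n/K$ subtrees of $F$, each with at most $\Delta K$ vertices. We call them *pieces*. They are used only in the analysis.

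**Claim.** If $F\subseteq H\subseteq G$, then all but at most $4n/K$ edges $e=uv\in H\setminus F$ satisfy $R_{H-e}(u,v)\le\ell$.

*Proof.* If $u$ and $v$ lie in the same piece, the resistance is at most $\Delta K$. Now contract the pieces. By (F), all but $4n/K$ of the remaining edges $e$ admit a unit flow $\theta$ between their contracted ends that avoids $e$ and has energy at most 1.

Extend $\theta$ to a flow from $u$ to $v$ by routing along the tree of each piece. A piece $P$ has at most $\Delta^2K$ boundary edges. By Cauchy–Schwarz, the squared flow on each of its tree edges is at most
$$(\Delta^2K+1)\Big(|P\cap\{u,v\}|+\sum_{f\in\partial P}\theta_f^2\Big).$$
The second factor sums to at most 4 over all pieces. The total energy is therefore at most $1+4\Delta K(\Delta^2K+1)\le\ell$. ∎

**The algorithm.** Let $H$ consist of $F$ together with each other edge independently with probability $t$. Keep every edge of $H$.

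For $uv\notin H$, run $\lceil80\sqrt n\rceil\lceil5\ln(1/t)\rceil$ stopped walks in $H$ from each of $u$ and $v$. Abandon any walk that makes more than $L=\lceil8\Delta/\lambda\rceil$ moves. Drop $uv$ if two completed walks from opposite sides have the same endpoint.

The stretch is always at most $2L$. Each move costs $O(\Delta^2K)$ probes, which gives the probe bound.

**Size.** By the claim and Proposition 6, the number of edges $e\in H\setminus F$ whose ends are not $\mathbf 1$-ambiguous in $H-e$ is at most
$$4n/K+300(1+\ell)^2\lambda n\ln n\le\varepsilon tn/4 .$$
For $e\notin F$, the event $e\in H$ has probability $t$ and is independent of $H-e$. Taking expectations and dividing by $t$ gives
$$\sum_{e\notin F}\Pr[\text{the ends of }e\text{ are not }\mathbf 1\text{-ambiguous in }H-e]\le\varepsilon n/4 .$$

Now suppose that $e\notin H$ has $\mathbf 1$-ambiguous ends. A walk makes at most $\Delta/\lambda$ moves in expectation, so it is abandoned with probability at most $1/8$. The endpoint measures of the completed walks thus dominate a common vector of mass at least $1/4$. This vector has $\ell_2$ norm at least $1/(4\sqrt n)$.

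Apply Lemma 7, giving abandoned walks on the two sides different dummy outcomes. The edge is kept with probability at most $(4/5)^{5\ln(1/t)}\le t$.

Since $t|E|\le\varepsilon n/4$, the expected size of the output is at most
$$|F|+t|E|+\varepsilon n/4+t|E|\le(1+\varepsilon)n.\qquad∎$$

## 6. Proof of Theorem 4

We compute upper bounds on effective resistances by testing how far the graph can be subsampled before the ends of an edge stop meeting. This follows the robust-connectivity approach of Kapralov and Panigrahy [KP12]. Our walks may be long, so we first show that they travel only a short distance in the resistance metric.

**Lemma 9.** If all stopping rates are at least $\lambda\in(0,1]$, then $p_u^H(x)\le\exp(-\lambda R_H(u,x)/3)$.

*Proof.* We may assume that $u\ne x$ and that $H$ is connected. Let $\phi$ solve $L_H\phi=\mathbf 1_u-\mathbf 1_x$ with $\phi_x=0$, so that $\phi_u=R_H(u,x)$.

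The unit electrical flow is acyclic, so it is a convex combination of simple paths. Hence $|\phi_z-\phi_y|\le1$ on every edge, and $\sum_{y\sim z}|\phi_z-\phi_y|\le2$ at every vertex.

Put $\theta=\lambda/3$ and $f=\exp(-\theta\phi)$. Using $\exp(a)\le1+a+a^2$ for $|a|\le1$, we get
$$\frac{(L_Hf)_z}{f_z}=\sum_{y\sim z}\big(1-\exp(\theta(\phi_z-\phi_y))\big)\ge-\theta-2\theta^2\ge-\lambda .$$
Thus $A_Hf\ge0$. By (1), the function $\psi_z=f_z-p_z^H(x)$ satisfies $(A_H\psi)_z\ge0$ for $z\ne x$. Also $\psi_x\ge0$. At a negative minimum $z$ of $\psi$ we would have $(A_H\psi)_z<0$. Hence $\psi\ge0$, and in particular $\psi_u\ge0$. ∎

Use the rates of Section 3 with $\lambda=1/\ln n$, and put $\rho=60\ln^2n+2$. By Lemma 9, a trial ends at resistance more than $30\ln^2n$ from its start with probability at most $n^{-9}$. A call to $\mathrm{Meet}$ starts $O(n\log^4n)$ trials, and every marked vertex is within distance one of an endpoint. By the triangle inequality, for any fixed port values,
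$$R_{G_s-e}(u,v)>\rho\quad\Longrightarrow\quad\Pr[\mathrm{Meet}(e,s)\text{ succeeds}]\le n^{-7}.\tag{6}$$

**The estimates.** For $0\le j\le J=\lceil\log_4n\rceil$, let $\beta_j(e)$ be the probability that $\mathrm{Meet}(e,2^{-j})$ succeeds with fresh port values. Run this experiment $O(\log n)$ times independently. Say that $e$ *passes level $j$* if at least half the runs succeed.

By Hoeffding's inequality, w.h.p. the following holds for all $e$ and $j$: passing implies $\beta_j(e)\ge1/3$, and failing implies $\beta_j(e)\le2/3$. Assume this event.

Set $\tau_e=4\rho\,4^{-j}$ for the largest level $j$ that $e$ passes. Set $\tau_e=1$ if it passes none. Computing $\tau_e$ takes $O(\sqrt m\log^6n)$ probes.

**They are upper bounds.** Suppose that $\beta_j(e)\ge1/3$, and let $s=2^{-j}$. By (6), $R_{G_s}(u,v)\le\rho$ with probability at least $1/4$. Let $f$ minimize $f^\top L_Gf$ subject to $f_u-f_v=1$. Then
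$$\frac1{4\rho}\le\mathbb E\,\frac1{R_{G_s}(u,v)}\le\mathbb E\,f^\top L_{G_s}f=\frac{4^{-j}}{R_G(u,v)}.$$
Since also $R_G(u,v)\le1$, we have $\tau_e\ge R_G(u,v)$ for every edge.

**Their sum is small.** Suppose that $\beta_j(e)\le2/3$, and again let $s=2^{-j}$. By Proposition 8, with probability at least $1/4$ the ends of $e$ are not good in $G_s-e$. Independently of this event, $e\in G_s$ with probability $4^{-j}$.

On the other hand, (F) and (5) with $\ell=1$ show that $G_s$ always has only $O(n)$ edges $e$ whose ends are not good in $G_s-e$. Hence only $O(4^jn)$ edges have $\beta_j(e)\le2/3$, and only these can fail level $j$.

An edge whose largest passed level is $j<J$ fails level $j+1$. Therefore
$$\sum_e\tau_e\le O(n)+\sum_{j<J}4\rho\,4^{-j}\cdot O(4^{j+1}n)+4\rho\,4^{-J}|E|=O(n\log^3n).$$

**Sampling.** We use the Spielman–Srivastava theorem [SS11] in its independent-sampling form (see [CLM+15]). Suppose that $\tau_e\ge R_G(u,v)$ for every edge $e=uv$. Keep each edge independently with probability $\pi_e=\min\{1,C\varepsilon^{-2}\tau_e\ln n\}$, and give it weight $1/\pi_e$. Then w.h.p. the result is a $(1\pm\varepsilon)$ spectral approximation of $G$.

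This step needs no further probes. By a Chernoff bound, w.h.p. it keeps $O(\varepsilon^{-2}n\log^4n)$ edges. ∎

## 7. Proof of Theorem 2

We hide a random graph among cliques, so that each of its edges is expensive to find. A random double cover, as in the lower bound of [Yos26], then forces the algorithm to find a cycle of such edges.

Let $h=\lceil160k/n\rceil$. Let $D$ be the largest multiple of $h$ not exceeding $m/(2n)$, and let $N=\lfloor n/(4D)\rfloor$. If $c$ is small enough, then $N$ exceeds any prescribed constant, and
$$D\ge\max\{h,\ m/(4n)\},\qquad ND\ge n/8,\qquad hND\ge20k .$$

**The base graph $B$.** Take $N$ left cliques and $N$ right cliques, each with $D$ vertices. Split each clique into $h$ equal groups, numbered $1,\dots,h$. Put $M=ND/h$.

For each $(a,b)\in[h]^2$, add an independent uniform perfect matching between the $M$ left vertices with group number $a$ and the $M$ right vertices with group number $b$. Call these $hND$ edges *links*. Order every adjacency list independently and uniformly.

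A *slot* is a pair $(x,b)$, where $x$ is a left vertex and $b\in[h]$. It names the link from $x$ to a right vertex with group number $b$.

**The input graph.** Choose one *twisted* slot. Give each clique an independent uniform bit, and let $\xi_x$ be the bit of the clique containing $x$. The *sign* of an edge $xy$ of $B$ is
$$\eta_{xy}=\xi_x+\xi_y+\mathbf 1[xy\text{ is the link in the twisted slot}]\pmod 2 .$$
The graph $G$ has vertices $(x,z)$ for $z\in\mathbb Z_2$. Each edge $xy$ of $B$ lifts to the two edges $(x,z)(y,z+\eta_{xy})$, and the list orders are inherited. The remaining $n-4ND$ vertices form a path, attached at the end of the list of a fixed vertex. Then $G$ is simple and has at most $nD+n\le m$ edges.

The two lifts of the twisted link form a cut: they are the only lifted edges between the vertices with $z=\xi_x$ and those with $z\ne\xi_x$.

Moreover, $G$ is connected whenever $B$ minus the twisted link is connected. If that graph is disconnected, its smallest component consists of $j$ left and $j$ right cliques for some $1\le j\le N/2$. It must be closed under the $h^2-1$ intact matchings. So $G$ is disconnected with probability at most
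$$\sum_{1\le j\le N/2}\binom Nj^2\binom{ND/h}{jD/h}^{-(h^2-1)}\le N^{4-h^2}\le\frac1{20}.$$

**The algorithm must find a cycle.** Suppose that the LCA makes at most $q$ probes, and truncate it at $q$ probes on disconnected inputs. Choose a uniform slot $\sigma$ and query both lifts of its link.

Each probe to $G$ can be answered from at most one probe to $B$, together with the sign of the link that this probe exhibits, if any. Call a link *found* if it is so exhibited or is the link in $\sigma$. Define two events:

- $\mathcal F$: the found links form a forest in the multigraph obtained by contracting the cliques.
- $\mathcal D$: both queried edges are dropped.

Let $\Pr_1$ refer to twisting $\sigma$ itself, and $\Pr_0$ to twisting one fixed slot. Given $B$, $\sigma$ and the tape, the execution is a decision tree on the signs of the found links. The signs on any forest are independent and uniform, whichever slot is twisted. Hence
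$$\Pr\nolimits_0[\mathcal D\cap\mathcal F]=\Pr\nolimits_1[\mathcal D\cap\mathcal F]\le\tfrac13+\tfrac1{20}.$$
The inequality holds because dropping both twisted edges disconnects the output.

Under $\Pr_0$, the slot $\sigma$ is independent of the input and the tape. An output with at most $k$ edges meets at most $k\le hND/20$ slots. Thus $\Pr_0[\mathcal D]\ge\frac23-\frac1{20}-\frac1{20}$, and so
$$\Pr\nolimits_0[\mathcal F\text{ fails}]>1/6.\tag{7}$$

**Finding a cycle is expensive.** Under $\Pr_0$, the sign of a link is determined by its endpoints and by bits independent of $B$. So the experiment is a randomized algorithm that is told the link in $\sigma$ and then makes at most $Q=2q$ probes to $B$. Suppose, for a contradiction, that
$$Q\le\gamma\sqrt N\,D/h,\qquad\gamma=1/400 .$$
Then $Q+1\le M/2$.

View the list of each vertex as a uniform bijection from its ports to its *roles*, namely its $D-1$ clique neighbors and its $h$ matchings. A probe reveals the role of at most one port. It also reveals at most one constraint of the form "$xy$ is a link" or "$xy$ is not a link". Given the history, the bijections and matchings are independent and uniform subject to what has been revealed.

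Any pair $xy$ not yet found is a link with conditional probability at most $2/M$. Indeed, take a consistent matching containing $xy$, and exchange the partners of $x$ and $x'$. Here $x'$ ranges over the $M$ vertices on the same side of this matching as $x$, including $x$ itself. Each constraint excludes at most one $x'$, so at least $M/2$ choices remain consistent. The resulting matching determines both $x'$ and the original matching.

If $\mathcal F$ fails, then one of the following three events occurs.

1. *An adjacency probe finds a new link.* This has probability at most $2Q/M\le2\gamma$.

2. *Neighbor probes find more than $\sqrt N/10$ new links.* At a vertex with fewer than $D/2$ revealed ports, an unrevealed port leads to a link with probability at most $2h/D$. At most $2Q/D$ vertices ever have $D/2$ or more revealed ports, and they carry at most $2Qh/D$ links. The expected number of new links is therefore at most $4Qh/D\le4\gamma\sqrt N$. By Markov's inequality, this event has probability at most $40\gamma$.

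3. *Before either of these happens, a neighbor probe closes a cycle.* Suppose that $z$ links have been found and a new one is being revealed. To close a cycle, its far end must lie in one of at most $z$ cliques on the opposite side. This has conditional probability at most $z(D/h)(2/M)=2z/N$. Summing over $z\le\sqrt N/10$ gives at most $1/50$.

The total is at most $42\gamma+1/50<1/6$, contradicting (7). Since $\sqrt N\,D\ge\sqrt{m/32}$ and $h\le161k/n$, we conclude that
$$q>\frac{\gamma\sqrt N\,D}{2h}=\Omega\!\left(\frac{n\sqrt m}k\right).\qquad∎$$

## 8. What remains open

The upper and lower bounds match for fixed $\varepsilon$, up to logarithmic factors. We have not determined the dependence on $\varepsilon$. On very dense graphs with small $\varepsilon$, the bound $\tilde O(n/\varepsilon)$ of [BF24] can be smaller than ours. We count probes, and have not optimized running time or the length of the random tape. We also do not know whether polylogarithmic stretch is achievable with $\tilde O(n)$ edges and $\tilde O(\sqrt m)$ probes when degrees are unbounded.
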